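\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bP}{\mathbf P_0}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\vv}{\mathsf v}
\newcommand{\rt}{\mathrm{root}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}
\title[Exponentially many Ginzburg--Landau solutions]{On Brezis' open problem 2.4:\\
exponentially many solutions without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
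\begin{document}
\begin{abstract}
We prove that in every sufficiently large degree $d$ the planar Ginzburg--Landau
equation has at least $e^{d^2/16}$ geometrically distinct entire solutions with
modulus tending to one, none of which has any symmetry. Each solution consists of
the order of $d^2$ vortices, arranged in nested clusters. The proof has three
ingredients. The first is a gluing theory whose constants do not depend on the
number of vortices. The second is an expansion of the potential energy of a
triangular cluster. The third is a maximum principle on a tree, which determines
the sizes of all the clusters.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the number and the shape of the solutions $u:\R^2\to\C$ of
\begin{equation}\label{equation}
 -\Delta u=u(1-|u|^2)\quad\text{in }\R^2,\qquad \lim_{|x|\to\infty}|u(x)|=1.
\end{equation}
Every solution has a degree $d=\deg(u,\infty)$. Each degree $q\ne0$ contains the
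standard vortex $V_q=f_{|q|}(|x|)e^{iq\theta}$, see \cite{HH,PR}. If $u$ is a
solution, then so is $T\circ u\circ g$ for every isometry $g$ of the plane and
every $T\in O(2)$. We call these solutions \emph{equivalent} to $u$, and we call
$(g,T)$ a \emph{symmetry} of $u$ if $T\circ u\circ g=u$. Open Problem~2.4 of
Brezis \cite{Brezis} asks whether each degree contains only one equivalence class.

Several results point towards rigidity. The potential energy is always finite, by
Chen--Wei--Yan--Yang \cite{CWYY} and Lin--Yang--Yang--Yuan--Zhang \cite{LYYYZ}.
It therefore obeys the identity of Brezis--Merle--Rivi\`ere \cite{BMR},
\begin{equation}\label{quant}
 \int_{\R^2}(1-|u|^2)^2\,dx=2\pi d^2 .
\end{equation}
In particular, solutions of degree zero are constant. Mironescu \cite{Mironescu}
proved uniqueness in degree $\pm1$. Del Pino--Liu--Musso--Wei--Yang \cite{DLMWY}
proved that $V_2$ and $V_3$ are nondegenerate, and Liu--Zhao \cite{LZ} showed that
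every nonconstant stable solution is equivalent to $V_1$.

In bounded domains, solutions with several vortices are governed by the
renormalized energy of Bethuel--Brezis--H\'elein \cite{BBH}, and they can be
constructed by gluing \cite{PR,DKM}. Ovchinnikov--Sigal \cite{OS} proposed to do
the same in the plane, starting from equilibria of point vortices. The difficulty
is that such equilibria can be dilated freely, so that their size must be fixed by
a correction term. Esposito \cite{Esposito} and Kurzke \cite{Kurzke} found that
the first correction vanishes. For the integrable complex sine--Gordon~II
equation the size does remain free, and there is an explicit nonradial family
\cite{CGLYY}.

Recently Chen--Liu--Wei--Yang \cite{CLWY} answered the question of Brezis in the
negative. By a degree argument on cones they found a nonradial solution for at
least one $d\in\{8,9\}$. This solution is invariant under a dihedral group of
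order $2d$, and the symmetry is essential in its construction. Their work leaves
open how large the solution set is, and whether every solution must retain some
symmetry. Our main result addresses both questions.

\begin{theorem}\label{main}
There is $d_0$ such that, for every integer $d$ with $|d|\ge d_0$, equation
\eqref{equation} has at least $e^{d^2/16}$ pairwise inequivalent smooth solutions
of degree $d$. None of these solutions has a symmetry other than the identity.
\end{theorem}

By \eqref{quant}, the number of solutions is thus at least exponential in the
potential energy. The proof also describes the solutions. They are superpositions
of standard vortices of degrees $\pm1$ and $\pm2$, whose mutual distances can be
made as large as we wish by increasing $d_0$. We do not obtain an explicit $d_0$
or an upper bound for the number of solutions, and the theorem says nothing about
small degrees such as $d=2$.

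Let us explain the idea. An equilibrium of point vortices of degrees $d_j$
satisfies $d^2=\sum_jd_j^2$. The basic example is the \emph{triangle}: three
vortices of degree one at distance $t$ from a central vortex of degree $-1$. It is
shown in \cite[\S3]{CLWY} that the potential energy of widely separated unit
vortices exceeds the sum of the individual energies by at least a positive multiple
of $t^{-4}\log t$. There this surplus is used to exclude the escape of vortices.
We use it to construct solutions. By \eqref{quant}, the total surplus of a solution
is $2\pi(d^2-\sum_jd_j^2)$, an integer multiple of $2\pi$. A single large triangle
cannot supply this amount, but a very large number of triangles can share it.

We therefore arrange the triangles in a tree. Four triangles, with degrees
$2,2,2,-2$, form a much larger triangle of degree four, four of these form a
triangle of degree eight, and so on. A few additional vortices adjust the degree
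and make $d^2-\sum_jd_j^2$ positive. The Pohozaev identity then takes the form of
Kirchhoff's law for a current on the tree, which is absorbed by the smallest
triangles. The current through an edge is proportional to the cube of the ratio of
the two sizes, so the network determines every size and every orientation.
Finally, in each cluster of degree $\pm4$ we replace one of the three outer
triangles by $V_{\pm2}$. These choices are independent, and there are about
$d^2/16$ such clusters.

We borrow several ideas. The logarithmic term in the potential energy, with its
coefficient, appears as a lower bound in \cite[\S3]{CLWY}, and the cancellation
that precedes it is due to Kurzke \cite{Kurzke}. Here we need a two-sided expansion
for solutions of a projected equation, and we derive it by a different route.
Our perturbations are additive near the vortices and multiplicative away from
them, as in \cite{DKM}. Weighted norms that are uniform in the number of bumps are
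familiar for scalar equations, see for instance \cite{LWX}. Solutions without
symmetry of the nonlinear Schr\"odinger equation were obtained from balanced
networks by Ao--Musso--Pacard--Wei \cite{AMPW}.

The paper is organized as follows. Section~\ref{projected} solves the projected
equation, and Section~\ref{triangle} expands the potential energy of a triangle.
Section~\ref{trees} constructs the trees. Section~\ref{proof} solves the reduced
equations and proves Theorem~\ref{main}. An algebraic lemma on point vortices is
proved in Appendix~\ref{algebra}.

\section{The projected equation}\label{projected}

In this section we glue standard vortices placed on a sparse set. The equation is
solved up to a small real potential near each vortex, and no constant depends on
the number of vortices.

We identify $\R^2$ with $\C$ and write $\cS(u)=\Delta u+(1-|u|^2)u$. Throughout,
$\tau<1/100$ is a small positive absolute constant. For $Y\ge1$, the symbols
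$Y^{\nu+}$ and $Y^{\nu-}$ stand for $CY^{\nu+c\tau}$ and $C^{-1}Y^{\nu-c\tau}$,
and $Y^+=Y^{0+}$. The constants may change from line to line, and $c$ does not
depend on $\tau$. We take $\tau$ so small that the finitely many strict
inequalities between exponents used below survive these losses. To a real vector
field $X$ we associate the function $\widehat X=i(X_1-iX_2)$. For real $\psi$ we
have $\widehat{\nabla\psi}=2i\psi_z$, and $\widehat X=\psi_z$ implies
$\operatorname{div}X=0$.

We recall from \cite{HH,PR} that $f_q'>0$, that $f_q(s)=O(s^q)$ at zero, and that
\begin{equation}\label{profile}
 1-f_q^2-\frac{q^2}{s^2}=-\frac{\Delta f_q}{f_q}=\frac{2q^2}{s^4}+O(s^{-6})
 \quad\text{as }s\to\infty,
\end{equation}
where the expansion may be differentiated. The following result is
\cite[Theorem~3.2]{PR} for $|q|=1$ and \cite[Theorem~1.1]{DLMWY} for $|q|=2$.

\begin{lemma}\label{nondeg}
For $|q|\in\{1,2\}$, every bounded $C^2$ solution of $\cS'(V_q)\xi=0$ in $\R^2$ is a
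real linear combination of $iV_q$, $\partial_1V_q$ and $\partial_2V_q$.
\end{lemma}

\subsection{The approximate solution}
Consider finitely many points $a_j$, degrees $d_j\in\{\pm1,\pm2\}$, and lengths
$\ell_j\in[L,L^{1+\tau}]$, where $L$ is large. Set $\epsilon_j=\ell_j^{-2}$ and
\[
 F=\sum_j\frac{d_j}{z-a_j},\qquad H_j=F-\frac{d_j}{z-a_j},\qquad
 \Theta=\sum_jd_j\arg(z-a_j),\qquad \bP=\nabla\Theta,\qquad\fm=|F|^2 .
\]
Thus $\widehat{\mathbf P}_0=F$. We call the configuration \emph{admissible} if the
disks $B_{8\ell_j}(a_j)$ are disjoint and, for a fixed constant $C_0$,
\begin{equation}\label{admissible}
 \#\{i:|a_i-a_j|\le R\}\le C_0(1+R/\ell_j)^\tau\quad(R>0),\qquad
 |H_j(a_j)|\le\epsilon_j .
\end{equation}
In pointwise estimates, $a_j$ is a vortex nearest to $x$, and we write
$y=x-a_j=se^{i\theta}$, $r=1+s$ and $f=f_{|d_j|}(s)$. Inside a sum over $j$, the
symbols $y,s,\theta,f$ refer to the $j$th vortex. Angular means about $a_j$ are
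denoted by $\langle\cdot\rangle$. Put
\[
 g_j=\fm-d_j^2s^{-2}=2d_j\re(H_j/\bar y)+|H_j|^2,\qquad \beta_j=H_j'(a_j).
\]
Summing over dyadic annuli with \eqref{admissible}, we find for $k\le2$
\begin{equation}\label{fields}
\begin{aligned}
 &H_j=\beta_jy+O(\epsilon_j+\ell_j^{-3}s^2),\quad|\beta_j|\le C\epsilon_j,\quad
 |\nabla^kg_j|\le C\epsilon_js^{-k}&&(1\le s\le4\ell_j),\\
 &|\nabla^kF|\le Cr^{-1-k}(r/\ell_j)^\tau&&(s\ge\ell_j).
\end{aligned}
\end{equation}
For $s\le1$ we have $|H_j|\le C\epsilon_j$ and $|g_j|\le C\epsilon_j/s$.

Fix a smooth radial cutoff $\chi$, equal to one near $\overline{B_1}$ and supported
in $B_2$, and let $\chi_j=\chi(\cdot-a_j)$. The approximate solution is
$U=\rho_0e^{i\Theta}$, where
\begin{equation}\label{ansatz}
 1-\rho_0^2=W_0:=\fm+\sum_j\Big[\chi(y/\ell_j)\big(1-f^2-d_j^2s^{-2}\big)-\chi_jg_j\Big].
\end{equation}
In $B_{\ell_j}(a_j)$ this reads $\rho_0^2=f^2-(1-\chi_j)g_j$, so $U$ is smooth.

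\begin{lemma}\label{error}
We have $|\cS(U)|\le C\epsilon_jr^{-2}$, $|W_0|\le r^{-2+}$ and
$|\nabla\rho_0|\le r^{-3+}$.
\end{lemma}
\begin{proof}
The last two bounds follow from \eqref{profile} and \eqref{fields}. Next,
\[
 e^{-i\Theta}\cS(U)=\Delta\rho_0+(W_0-\fm)\rho_0+2i\bP\cdot\nabla\rho_0 .
\]
For $s\le\ell_j$ we have $W_0-\fm=-\Delta f/f-\chi_jg_j$ and
$|\bP\cdot\nabla f|\le f'|H_j|\le C\epsilon_jr^{-2}$. Moreover, $\rho_0-f$ vanishes
for $s\le1$ and obeys the bounds \eqref{fields} for $g_j$. This proves the estimate
in $B_{\ell_j}(a_j)$. For $s\ge\ell_j$, each of the three terms is
$O(r^{-4}(r/\ell_j)^{3\tau})$.
\end{proof}

\subsection{Linear theory}
For $1/2\le\nu\le3$ let $\omega_\nu=\sum_i\epsilon_i(1+|x-a_i|^2)^{-\nu/2}$. If
$i\ne j$, then $|x-a_i|\ge\max(s,L)$ and $\epsilon_i\le|x-a_i|^{2\tau}\epsilon_j$.
Hence the terms with $i\ne j$ contribute at most
$C\epsilon_j\max(r,L)^{-\nu+3\tau}$, and
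\begin{equation}\label{weights}
 \epsilon_jr^{-\nu}\le\omega_\nu\le C\epsilon_jr^{-\nu+3\tau}.
\end{equation}
Given a complex function $\xi$, let $\psi=\im(\xi/U)$ outside the disks $B_1(a_j)$,
and let $\psi_j$ be the mean of $\psi$ on $\{1<s<2\}$. Define
\[
 \Psi=\Big(1-\sum_j\chi_j\Big)\psi+\sum_j\chi_j\psi_j,\qquad\zeta=\xi-i\Psi U .
\]
Outside the disks $B_2(a_j)$ we have $\zeta=\fa e^{i\Theta}$ with $\fa$ real. We use
the norms
\[
 \|\xi\|=\sup\Big(\frac{|\zeta|+|\nabla\zeta|+|\Delta\zeta|}{\omega_{5/4}}
 +\frac{|\nabla\Psi|}{\omega_{3/4}}+\frac{|\Delta\Psi|}{\omega_{7/4}}\Big),\quad
 \|h\|_*=\sup\Big(\frac{|\re(e^{-i\Theta}h)|}{\omega_{5/4}}
 +\frac{|\im(e^{-i\Theta}h)|}{\omega_{7/4}}\Big),
\]
with essential suprema. The first is a Banach norm on the $C^1$ functions with
$\|\xi\|<\infty$, taken modulo $\R iU$. We look for $u=e^{i\Psi}(U+\zeta)$. Then
$e^{-i\Psi}\cS(u)=\cS(U)+\cL\xi+\mathcal N(\xi)$, where
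\begin{align*}
 \cL\xi&=\cS'(U)\zeta+2i\nabla\Psi\cdot\nabla U+iU\Delta\Psi=\cS'(U)\xi-i\Psi\cS(U),\\
 \mathcal N(\xi)&=2i\nabla\Psi\cdot\nabla\zeta+i\zeta\Delta\Psi-|\nabla\Psi|^2(U+\zeta)
 -|\zeta|^2U-(2\re(\bar U\zeta)+|\zeta|^2)\zeta .
\end{align*}
Outside the disks $B_2(a_j)$,
\begin{equation}\label{outer}
\begin{aligned}
 \re(e^{-i\Theta}\cL\xi)&=\Delta\fa-2\fa+(3W_0-\fm)\fa-2\rho_0\bP\cdot\nabla\Psi,\\
 \im(e^{-i\Theta}\cL\xi)&=\rho_0\Delta\Psi+2\nabla\rho_0\cdot\nabla\Psi+2\bP\cdot\nabla\fa .
\end{aligned}
\end{equation}
For $c=(c_j)$ with $c_j\in\C$, put $\mu_c=\sum_j\chi_j\re(\bar c_jy)$ and
$\|c\|=\max_j|c_j|/\epsilon_j$. We impose
\begin{equation}\label{ortho}
 \int\chi_j\,y\,\re(\bar U\xi)\,dx=0\qquad\text{for every }j .
\end{equation}

\begin{proposition}\label{linear}
If $L$ is large and the configuration is admissible, then for each $h$ with
$\|h\|_*<\infty$ there is a unique pair $(\xi,c)$ satisfying $\cL\xi=h+\mu_cU$ and
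\eqref{ortho}. Moreover $\|\xi\|+\|c\|\le C\|h\|_*$, where $C$ is independent of the
configuration.
\end{proposition}
\begin{proof}
Suppose that the estimate fails. Then there is a sequence of configurations and
solutions with $L\to\infty$, $\|\xi\|+\|c\|=1$ and $\|h\|_*\to0$.

\emph{Step 1. Convergence near the vortices.}
Choose any index $j$ in each configuration, and normalize $\xi$ by $\psi_j=0$. After
a translation and a constant change of phase, a subsequence satisfies $U\to V_q$ in
$C^2_{\rm loc}$, $\xi/\epsilon_j\to\xi_*$ in $C^1_{\rm loc}$ and $c_j/\epsilon_j\to c_*$.
Since $\omega_\nu/\epsilon_j\to(1+s^2)^{-\nu/2}$ locally,
\[
 \cS'(V_q)\xi_*=\chi\re(\bar c_*y)V_q,\qquad
 |\fa_*|+|\nabla\fa_*|\le Cs^{-5/4},\quad|\nabla\psi_*|\le Cs^{-3/4}\quad(s\ge2),
\]
where $\xi_*=e^{iq\theta}(\fa_*+if\psi_*)$. Test this equation on $B_R$ with
$\partial_kV_q=e^{iq\theta}(O(s^{-3})+iO(s^{-1}))$. The boundary term is
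$O(R^{-3/4})$, so $\int\chi\re(\bar c_*y)f\partial_kf=0$ for $k=1,2$, and $c_*=0$.
The second line of \eqref{outer} now gives $\Delta\psi_*=O(s^{-9/4})$. As
$\nabla\psi_*\to0$, it follows that $\psi_*=\lambda\log s+O(1)$, where
$2\pi\lambda=\lim\int_{\partial B_R}\partial_s\psi_*$. Testing with $iV_q$ shows
that these integrals vanish. Thus $\xi_*$ is bounded. By Lemma~\ref{nondeg},
\eqref{ortho} and the normalization, $\xi_*=0$. The equation also gives
$\Delta\xi/\epsilon_j\to0$ locally uniformly. Since $j$ was arbitrary, $\|c\|\to0$,
and for each fixed $R$ the supremum defining $\|\xi\|$ tends to zero on $\{r\le R\}$.

\emph{Step 2. The region $r\ge R$.}
By \eqref{outer}, \eqref{weights} and Lemma~\ref{error},
\[
 |\Delta\Psi|\le\eta\,\omega_{7/4},\qquad|\Delta\fa-2\fa|\le\eta\,\omega_{5/4},
 \qquad\eta=CR^{-1/4}+o(1),
\]
on $\{r\ge R\}$. By Step 1 the first inequality holds on the whole plane. Since
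$\nabla\Psi$ tends to zero at infinity, it is the gradient of the Newtonian potential
of $\Delta\Psi$. The inequality
$\int|x-x'|^{-1}(1+|x'|)^{-7/4}dx'\le C(1+|x|)^{-3/4}$, summed over the vortices,
yields $|\nabla\Psi|\le C\eta\,\omega_{3/4}$. For large $R$ we have
$(2-\Delta)\omega_{5/4}\ge\omega_{5/4}$ on $\{r\ge R\}$. The maximum principle and
interior estimates give $|\fa|+|\nabla\fa|+|\Delta\fa|\le C\eta\,\omega_{5/4}$ on
$\{r\ge R+1\}$. Hence $\|\xi\|\le CR^{-1/4}+o(1)$, a contradiction for large $R$.

\emph{Step 3. Existence.}
Fix the configuration. Let $0\le\varphi\le1$ be smooth, equal to zero on a disk
containing every $B_2(a_j)$ and to one near infinity. Put
\[
 \cL_0\xi=(\nabla-i\varphi\bP)^2\xi-2\varphi\re(e^{-i\Theta}\xi)e^{i\Theta}-(1-\varphi)\xi .
\]
For $\xi=e^{i\Theta}(A+iB)$, this equals $e^{i\Theta}(\Delta A-2A+i\Delta B)$ near
infinity. Consider $\cL_0$ on the space $\{\|\xi\|<\infty\}$ before taking the
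quotient. It is onto: solving the two scalar equations near infinity reduces us to
compactly supported data, for which the theorem of Lax and Milgram provides a
solution with $A$ exponentially decaying and $B$ bounded. In the kernel,
$B=\lambda\log|x|+O(1)$, and $\lambda=0$ implies $\xi=0$ by the energy identity. The
value $\lambda=1$ is attained by correcting $i\varphi e^{i\Theta}\log|x|$. So
$\cL_0$ has index one. The operator $\cL-\cL_0$ is of first order, and by
\eqref{outer} its two components gain a factor $|x|^{-1/2}$ at infinity. It is
therefore compact. Since $\cL(iU)=0$, the operator $\cL$ has index zero on the
quotient. The unknowns $c$ and the conditions \eqref{ortho} are equal in number, so
the estimate implies solvability.
\end{proof}

\subsection{The nonlinear problem}
\begin{proposition}\label{nonlinear}
If $L$ is large, then every admissible configuration has a unique pair $(\xi,c)$
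with $\|\xi\|+\|c\|\le C$ and \eqref{ortho} such that $u=e^{i\Psi}(U+\zeta)$ solves
\begin{equation}\label{proj}
 \Delta u+(1-|u|^2)u=\mu_cu .
\end{equation}
The function $u$ is smooth, $|u|\to1$ at infinity, and $\deg(u,\infty)=\sum_jd_j$. Its
zeros lie in the disks $B_1(a_j)$, and it has degree $d_j$ on $\partial B_1(a_j)$.
For fixed $d_j,\ell_j$, the numbers $c_j$ and the function $|u|^2\in C^1_{\rm loc}$
depend continuously on the points $a_j$.
\end{proposition}
\begin{proof}
We must solve $\cL\xi=-\cS(U)-\mathcal N(\xi)+\mu_c\zeta+\mu_cU$. By
Lemma~\ref{error}, $\|\cS(U)\|_*\le C$. Outside the disks $B_2(a_j)$ we have
$\im(e^{-i\Theta}\mathcal N)=2\nabla\Psi\cdot\nabla\fa+\fa\Delta\Psi$. On bounded
sets of pairs $(\xi,c)$, \eqref{weights} therefore gives
\begin{equation}\label{quadratic}
 |\mathcal N|\le\epsilon_j^2r^{-3/2+},\qquad
 |\im(e^{-i\Theta}\mathcal N)|\le\epsilon_j^2r^{-2+}.
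\end{equation}
In the same way, $\mathcal N(\xi)-\mu_c\zeta$ is Lipschitz in the norm
$\|\cdot\|_*$ with constant $CL^{-2}$. Proposition~\ref{linear} and the contraction
principle give the solution. Its properties follow from the bound on $\|\xi\|$ and
elliptic regularity. Continuity follows from local compactness and uniqueness.
\end{proof}

From now on $u$ denotes this solution and $W=1-|u|^2$. Since $\mu_c$ is real, the
current $\im(\bar u\nabla u)$ has zero divergence. This improves the decay of
$\nabla\Psi$. Let $\Pi$ be the orthogonal projection of $L^2(\R^2;\R^2)$ onto the
gradients. Outside the support of $X$, the function
\begin{equation}\label{kernel}
 \widehat{\Pi X}(z)=-\frac i{2\pi}\int\frac{(X_1+iX_2)(z')}{(z-z')^2}\,dz_1'dz_2'
\end{equation}
is holomorphic.

\begin{lemma}\label{phase}
We have $\nabla\Psi=\Pi X$, where
\begin{equation}\label{source}
 X=W_0\bP-\sum_j\chi(y/\ell_j)(1-f^2)d_j\nabla\theta+O(\epsilon_jr^{-2+}).
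\end{equation}
Moreover,
\begin{equation}\label{Xbound}
 |X|\le L^{-1}r^{-2+},\qquad|X|\le r^{-3+}+L^{-2}r^{-2+},\qquad
 \int_{B_R(a_j)}|X|\le L^{-1}R^+\quad(R\ge1).
\end{equation}
\end{lemma}
\begin{proof}
Define $X=\bP+\nabla\Psi-\im(\bar u\nabla u)-\sum_j\chi(y/\ell_j)(1-f^2)d_j\nabla\theta$.
All terms other than $\nabla\Psi$ have zero divergence, so
$\Delta\Psi=\operatorname{div}X$. The bound on $\|\xi\|$ gives
$\im(\bar u\nabla u)=\rho_0^2\bP+\nabla\Psi+O(\epsilon_jr^{-2+})$, which is
\eqref{source}. For $s\le\ell_j$, the explicit part of \eqref{source} corresponds to
$(1-f^2)H_j+(1-\chi_j)g_jF=O(\epsilon_j/r)$. For $s\ge\ell_j$ it is at most
$r^{-3+}$. This proves the pointwise bounds, and the integral bound follows from
\eqref{admissible}. Finally, $\nabla\Psi-\Pi X$ is harmonic and belongs to
$L^4+L^2$, so it vanishes.
\end{proof}

\section{The potential energy of a triangle}\label{triangle}

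The purpose of this section is to compute the surplus of potential energy carried
by one triangle in the field of all the other vortices. The error is controlled in
terms of the size of that triangle alone. Let $\varpi=e^{2\pi i/3}$.

\begin{proposition}\label{surplus}
Suppose that an admissible configuration contains four vortices with degrees
$\pm(-1,1,1,1)$ such that
\[
 a_1=0,\quad a_2=t,\quad|a_3-\varpi t|+|a_4-\bar\varpi t|\le L^{-5/4}|t|,\quad
 \ell_1=\dots=\ell_4=\ell\in[|t|/200,|t|/50].
\]
Let $L^{9/4}\le R\le L^3$. Suppose that $B_{10R}$ contains no other vortex and that
$F^e=F-\sum_{j\le4}d_j/(z-a_j)$ satisfies $|F^e|\le CR^{-1}(L^{-1}+|z|/R)$ in
$B_{4R}$. Then
\[
 \frac1{2\pi}\int_{B_R}W^2\,dx=4+\frac{24\log|t|}{|t|^4}
 +O\Big(\frac{\sqrt{\log|t|}}{|t|^4}\Big).
\]
\end{proposition}
\begin{proof}
Put $\epsilon=\ell^{-2}$. In $B_{2R}$ we have $|\nabla^kF|\le Cr^{-1-k}$ for $s\ge1$,
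with no loss in the exponent. Also $R^{-2}\le\epsilon^2$. We omit the index $j$ on
$g_j$ and $H_j$. Since $\langle H/\bar y\rangle=0$,
\begin{equation}\label{mean}
 \langle g\rangle=\langle|H|^2\rangle,\qquad
 |\partial_s^k\langle g\rangle|\le C\epsilon^2r^{2-k}\quad(s\le\ell,\ k\le2).
\end{equation}

\emph{Step 1. Elimination of $\zeta$.}
Define $W_*$ by \eqref{ansatz} with $1-f^2$ replaced by $sff'$, and put
$\mathsf z=W_*/\rho_0$ and $Z=\mathsf ze^{i\Theta}$. Then $Z$ is smooth,
$|Z|\le Cr^{-2}$, and
\[
 e^{-i\Theta}\big(\cS'(U)Z+2W_0U\big)
 =\Delta\mathsf z+(W_0-\fm)\mathsf z+2\rho_0(W_0-W_*)+2i\bP\cdot\nabla\mathsf z .
\]
For an isolated vortex $\mathsf z=sf'$, and this expression vanishes, as one sees by
differentiating the equation of $f(\lambda s)$ in $\lambda$. For $s\le\ell$, the
functions $W_0-W_*$ and $W_0-\fm+\chi_jg$ are those of the isolated vortex, and they
are $O(s^{-4})$. The differences $\mathsf z-sf'$ and $\rho_0-f$ vanish for $s\le1$
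and obey the bounds \eqref{fields} for $g$. For $s\ge\ell$ every term is
$O(r^{-4})$. Hence $\cS'(U)Z=-2W_0U+O(\epsilon r^{-2})$ in $B_R$.

We take the real scalar product of $\cS(U)+\cL\xi+\mathcal N=\mu_c(U+\zeta)$ with $Z$
on $B_R$, and move $\cS'(U)$ onto $Z$. The boundary term is at most
$\epsilon R^{-9/4+}$. The terms with $\mathcal N$ and with the remainder above are
$O(\epsilon^2)$, by \eqref{quadratic} and $|\zeta|\le\epsilon r^{-5/4+}$. So is the
term with $\mu_c$, because $|c_j|\le C\epsilon$ and $W_*$ is radial up to
$O(\epsilon)$ on $B_2(a_j)$. Thus
\[
 2\int_{B_R}W_0\re(\bar U\zeta)=\int_{B_R}W_*\Big(\frac{\Delta\rho_0}{\rho_0}+W_0-\fm\Big)
 -2\int_{B_R}W_*\bP\cdot\nabla\Psi+O(\epsilon^2).
\]
Since $W^2=W_0^2-4W_0\re(\bar U\zeta)+O(|\zeta|^2)$, we obtain
\begin{equation}\label{split}
 \int_{B_R}W^2=\int_{B_R}\mathcal J+4\int_{B_R}W_*\bP\cdot\nabla\Psi+O(\epsilon^2),\qquad
 \mathcal J=W_0^2-2W_*\Big(\frac{\Delta\rho_0}{\rho_0}+W_0-\fm\Big).
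\end{equation}

\emph{Step 2. Reduction of $\mathcal J$ to $|F|^4$.}
Since $F$ is holomorphic,
$\mathcal J_0:=\fm^2+\frac14\Delta(\fm^2)=\fm^2+\fm\Delta\fm$ away from the
vortices. For $2\le s\le\ell$ we have $\rho_0^2=f^2-g$, and hence
\[
 \frac{\Delta\rho_0}{\rho_0}+W_0-\fm=\frac{\Delta\rho_0}{\rho_0}-\frac{\Delta f}f
 =-\frac12\Delta g+\mathcal Tg+O(\epsilon^2s^{-2}).
\]
Here $\mathcal T=O(s^{-2})\Delta+O(s^{-3})\partial_s+O(s^{-4})$ has radial
coefficients. Therefore $\mathcal Tg=O(\epsilon s^{-4})$ and, by \eqref{mean},
$\langle\mathcal Tg\rangle=O(\epsilon^2s^{-2})$. The function $W_*-\fm$ is radial and
$O(s^{-4})$. Using \eqref{profile} and \eqref{mean}, we find
\begin{align*}
 \langle\mathcal J\rangle&=(1-f^2)^2+\langle2s^{-2}g+4s^{-4}g+g^2+\fm\Delta g\rangle
 +O(\epsilon^2s^{-4}),\\
 \mathcal J_0&=s^{-4}+4s^{-6}+2s^{-2}g+4s^{-4}g+g^2+\fm\Delta g .
\end{align*}
For $s\le2$, \eqref{mean} gives $\langle\mathcal J\rangle=(1-f^2)^2+O(\epsilon^2)$.
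For $s\ge\ell$ we have $\mathcal J-\mathcal J_0=O(r^{-6})$. Let
$\Omega=B_R\setminus\bigcup_jB_2(a_j)$. Since $\int_{\R^2}(1-f^2)^2=2\pi$,
\[
 \int_{B_R}\mathcal J=8\pi+\int_\Omega\mathcal J_0-4\int_{s>2}(s^{-4}+4s^{-6})+O(\epsilon^2).
\]
On $s=2$ we have $\partial_s\langle\fm^2-s^{-4}\rangle=O(\epsilon^2)$. By the
divergence theorem, $\frac14\int_\Omega\Delta(\fm^2)$ cancels the terms $4s^{-6}$ up
to $O(\epsilon^2)$. Consequently
$\int_{B_R}\mathcal J=8\pi+\int_\Omega|F|^4-\pi+O(\epsilon^2)$.

\emph{Step 3. The integral of $|F|^4$.}
Following \cite{Kurzke} and \cite[\S3]{CLWY}, write $F^2=-T'+B$ with
$T=\sum_{j\le4}(z-a_j)^{-1}$. Near $a_j$,
\[
 T=y^{-1}+T_j+O(\epsilon y),\qquad B=B_jy^{-1}+O(\epsilon),\qquad B_j=2d_jH_j(a_j).
\]
The exact triangle is an equilibrium, so $|B_j|\le CL^{-9/4}$. If $F^e$ were zero,
$B$ would be the sum of its four simple poles. The bound on $F^e$ thus gives
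$|B|\le C(L^{-9/4}r^{-1}+R^{-2})$ in $\Omega$, and $\int_\Omega|B|^2=O(\epsilon^2)$.
Since $|T'|^2=\frac14\Delta|T|^2$ and $T'\bar B=\partial_z(T\bar B)$, integration by
parts yields
\[
 \int_\Omega|T'|^2=\pi+O(\epsilon^2),\qquad
 \int_\Omega T'\bar B=-\pi\sum_jT_j\overline{B_j}+O(\epsilon^2).
\]
For the exact triangle $T_j=2\bar a_j/|t|^2$, so this holds here up to
$O(L^{-9/4})$. Because $\sum_{i<j\le4}d_id_j=0$, we have
$\sum_ja_jB_j=2\sum_jd_ja_jF^e(a_j)=O(|t|L^{-13/4})$. Hence
$\sum_jT_j\overline{B_j}=O(L^{-17/4})=O(\epsilon^2)$. We conclude that
$\int_{B_R}\mathcal J=8\pi+O(\epsilon^2)$.

\emph{Step 4. The logarithmic term.}
In the last integral of \eqref{split} we may replace $W_*\bP$ by
$X_*=W_*\bP-\sum_j\chi(y/\ell)sff'd_j\nabla\theta$, since the subtracted fields have
compact support and zero divergence. Let $h_j=\beta_jy/\bar y$. For $2\le s\le\ell$,
\eqref{fields} shows that $\widehat X_*$ and the explicit part of \eqref{source}
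both equal
\[
 \frac{H}{s^2}+\frac{d_jg}y+O(\epsilon s^{-2}+\ell^{-3})
 =\frac{2\beta_j}{\bar y}+\frac{\bar\beta_j\bar y}{y^2}+O(\epsilon s^{-2}+\ell^{-3}),
\]
and the main term is $\partial_z(\re h_j+3i\im h_j)$. They are $O(\epsilon)$ for
$s\le2$ and $O(r^{-3})$ for $s\ge\ell$. Put $\varphi_j=\chi(y/\ell)-\chi(y)$ and
define $X^\sharp$ by
$\widehat{X^\sharp}=\sum_j\partial_z[\varphi_j(\re h_j+3i\im h_j)]$. Then
\[
 \|X_*\mathbf 1_{B_R}-X^\sharp\|_{L^2}+\|X\mathbf 1_{B_{2R}}-X^\sharp\|_{L^2}\le C\epsilon,
 \qquad\|X^\sharp\|_{L^2}\le C\epsilon\sqrt{\log\ell}.
\]
By \eqref{kernel} and \eqref{Xbound}, the part of $X$ outside $B_{2R}$ contributes at
most $L^{-1}R^{-1+}\le\epsilon$ to $\|\nabla\Psi\|_{L^2(B_R)}$. Moreover,
$\Pi X^\sharp=\frac32\nabla\sum_j\varphi_j\im h_j$. Therefore
\[
 \int_{B_R}X_*\cdot\nabla\Psi=\|\Pi X^\sharp\|_{L^2}^2+O(\epsilon^2\sqrt{\log\ell})
 =9\pi\sum_j|\beta_j|^2\log\ell+O(\epsilon^2\sqrt{\log\ell}).
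\]
For the exact triangle, $\beta_1=0$ and $|\beta_j|=\frac23|t|^{-2}$ for $j=2,3,4$.
Thus $\sum_j|\beta_j|^2=\frac43|t|^{-4}(1+O(L^{-1}))$, and \eqref{split} gives the
result.
\end{proof}

\section{Trees of vortices}\label{trees}

We now describe the configurations to which Proposition~\ref{nonlinear} will be
applied. We first choose the degrees, then solve a model network which predicts
the size of each cluster, and finally introduce a box of configurations around this
prediction. There are two large parameters. We fix an integer $k_0$ first, and then
take $d>0$ large in terms of $k_0$.

\subsection{Equilibria and degrees}
Let $\gamma_1,\dots,\gamma_n$ satisfy $\gamma_1\gamma_2\ne0$ and
$\sum_{i<l}\gamma_i\gamma_l=0$. For distinct points $b_i$ with $b_1=0$ and $b_2=1$,
set $A_i(b)=\sum_{l\ne i}\gamma_l/(b_i-b_l)$. We call $b^0$ a \emph{nondegenerate
equilibrium} if $A_i(b^0)=0$ for $i\ge3$ and the matrix
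$J=(\partial A_i/\partial b_l)_{i,l\ge3}$ is invertible at $b^0$. Then also
$A_1(b^0)=A_2(b^0)=0$, because $\sum\gamma_iA_i=\sum\gamma_ib_iA_i=0$. When
$\gamma_i\ne0$ we put
\[
 \kappa_i=\frac3{\gamma_i}\sum_{l\ne i}\frac{\gamma_l}{(b_i^0-b_l^0)^3}.
\]
For the triangle, $\gamma=(-1,1,1,1)$ and $b^0=(0,1,\varpi,\bar\varpi)$. Direct
computation gives
\[
 J=\frac13\begin{pmatrix}2\varpi&-1\\-1&2\bar\varpi\end{pmatrix},\qquad
 \det J=\frac13,\qquad\kappa=(9,-3,-3,-3).
\]
Its field is
\[
 G(z)=\frac{3z^2}{z^3-1}-\frac1z=\frac2z+\frac3{z^4}+O(z^{-7}),
\]
which has a simple zero at $-2^{-1/3}$. Adjoining $\gamma_5=0$ and $b_5^0=-2^{-1/3}$
therefore gives another nondegenerate equilibrium. For the top of the tree we use
the following lemma, proved in Appendix~\ref{algebra}.

\begin{lemma}\label{generic}
For every integer $p\ge2$ and every $h\in(0,1)$ there is $\gamma\in\R^{p^2}$ with
$\sum\gamma_i=p$ and $\sum\gamma_i^2=p^2$, whose entries have distinct absolute
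values in $(1-h,1+h)$, and which has a nondegenerate equilibrium with all
$\kappa_i\ne0$.
\end{lemma}

Let $h=2^{-k_0}$. Consider sequences with $Q_k=2^k$ for $0\le k\le k_0$ and
\[
 Q_k=2Q_{k-1}+m_k,\qquad m_k\in\{1,2\},\qquad\text{for }k>k_0 .
\]
As the digits $m_k$ vary, $Q_k$ takes every integer value in
$[2^k(1+h)-1,\,2^k(1+2h)-2]$. For each integer $p\in[8/h,16/h]$, fix a vector
$\gamma$ from Lemma~\ref{generic} with tolerance $h/8$. Given $d$, choose $K$ so that
$2^{1-K}d/(1+\frac32h)\in[8/h,16/h)$, and let $p$ be an integer nearest to this
number. Then $2^{1-K}|\gamma_i|d/p\in[1+\frac98h,1+\frac{15}8h]$ for all $i$. Round
the numbers $\gamma_id/p$ to integers with sum $d$, and transfer
$\lfloor d^\tau\rfloor$ units between the first two in the direction that decreases
the sum of the squares. Since $\gamma_1\ne\gamma_2$, we obtain integers $d_i$ with
\begin{equation}\label{topdegrees}
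 \sum_id_i=d,\qquad d_i=\frac dp\gamma_i+O(d^\tau),\qquad
 \delta_{\rt}:=d^2-\sum_id_i^2\asymp d^{1+\tau},
\end{equation}
with constants depending on $k_0$. For large $d$ the numbers $|d_i|$ are distinct,
and each of them equals $Q_{K-1}$ for a suitable sequence of digits.

We define a rooted tree whose vertices are \emph{nodes} or \emph{vortices}. Each
vertex $v$ has a degree $d_v$. The root is a node of height $K$ and degree $d$. Its
children are nodes of height $K-1$ with degrees $d_i$, and below each child we use
its own sequence $(Q_k)$.
\begin{itemize}
\item A node of height $k<K$ and degree $\pm Q_k$ has four children with degrees
$\pm Q_{k-1}(-1,1,1,1)$. The first is \emph{central} and the others are \emph{outer}.
If $k>k_0$, it has a fifth child, which is a vortex of degree $\pm m_k$.
\item The first four children are nodes of height $k-1$, with two exceptions. If
$k=1$, they are vortices. If $k=2$, exactly one outer child is a vortex, of degree
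$\pm2$.
\end{itemize}
The choice of this outer child at each of the $M=p^24^{K-3}$ nodes of height two is
called a \emph{pattern}. There are $3^M$ patterns.

Each node $v$ carries an equilibrium $(\gamma,b^0)$ and a unit of charge $q_v$. At the
root we use the equilibrium from Lemma~\ref{generic} and $q_v=d/p$. Elsewhere we use
the triangle, with the fifth point when $k>k_0$, and $q_v=\pm Q_{k-1}$. If $w$ is
the $i$th child of $v$, we write $v=\hat w$, and $\gamma_w,\kappa_w,A_w$ for
$\gamma_i,\kappa_i,A_i$. We set
\[
 \delta_v=d_v^2-\sum_{\hat w=v}d_w^2,\qquad\Lambda_k=2^{\max(k,k_0)/3}.
\]
At height $k$ we have $d_w=q_v(\gamma_w+O(\Lambda_k^{-2}))$. Moreover, $\delta_v=0$
for $k\le k_0$, and $\delta_v=4m_kQ_{k-1}\in[2^{k+1},2^{k+3}]$ for $k_0<k<K$.
Constants attached to the root depend on $k_0$. Since $K$ is chosen afterwards, they
are at most $\Lambda_K^\tau$, and we absorb them in the exponents $\pm$ or in the
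slack of strict inequalities between exponents.

\subsection{The model network}
Let $\sigma_0=\frac{k_0}4\log2$. We look for real numbers $\sigma_v$ and currents
$I_v>0$, indexed by the nodes, with the convention $I_\rt=0$, such that
\begin{align}
 I_w&=|\kappa_w|d_w^2e^{3(\sigma_w-\sigma_{\hat w})}&&\text{if $w$ is not the root},\label{ohm}\\
 I_v+\delta_v&=\sum_{\hat w=v,\ w\text{ a node}}I_w&&\text{if $v$ has height at least two},\label{kirchhoff}\\
 I_v&=24\sigma_0e^{-4\sigma_v}&&\text{if $v$ has height one}.\label{leaf}
\end{align}

\begin{lemma}\label{network}
This system has a unique solution. At heights $k\ge2$ it is independent of the
pattern. Every node $v$ of height $k<K$ satisfies
\[
 \Lambda_k^{-3-}\le I_v/d_v^2\le\Lambda_k^{-3+},\qquad\text{and}\qquad
 k_0^{-C}\le2^{k_0}I_v/d_v^2\le k_0^C\quad\text{if }k\le k_0 .
\]
\end{lemma}
\begin{proof}
\emph{Step 1. Solvability.}
We claim that, for a node $v$ of height $k<K$, the equations below $v$ have a unique
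solution for each $I_v>0$, and that $\sigma_v=\Sigma_k(I_v)$ with $\Sigma_k$ smooth and
decreasing. Here $\Sigma_k$ depends only on the sequence $(Q_k)$. For $k=1$ this is
\eqref{leaf}. If it holds for the children of $v$, then \eqref{ohm} reads
\begin{equation}\label{step}
 \sigma_v=\Sigma_{k-1}(I_w)+\tfrac13\log(|\kappa_w|d_w^2/I_w).
\end{equation}
Each $I_w$, and hence their sum, is thus a decreasing bijection of $\sigma_v\in\R$
onto $(0,\infty)$. This proves the claim, and the same argument solves
\eqref{kirchhoff} at the root. Let $e_k(I)=-3I\Sigma_k'(I)$. Differentiating
\eqref{step} and \eqref{kirchhoff}, we obtain
\[
 e_k=k-\tfrac14\quad(k\le k_0),\qquad e_k(I)\ge\frac I{I+\delta_v}\quad(k<K).
\]
Below the root, outer siblings of height $k$ carry a common current $I_o$. The current
$I_c$ of their central sibling satisfies, by \eqref{step},
\begin{equation}\label{sibling}
 \log\frac{I_c}{I_o}+\int_{I_o}^{I_c}e_k(I)\frac{dI}I=\log3 .
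\end{equation}
In particular $I_o\le I_c\le3I_o$.

\emph{Step 2. Lower bound for $k\ge k_0$.}
Along a descending path write $Y_k=2^{-k}I_v$, where $v$ has height $k$. For
$k_0\le k\le K-2$, each child receives at least one sixth of the right side of
\eqref{kirchhoff}, and an outer child receives at most one quarter. Hence
\[
 Y_k\ge\max(\tfrac12,\tfrac13Y_{k+1}),\qquad\text{and}\qquad
 Y_k\le\tfrac12(Y_{k+1}+8)\quad\text{for an outer child}.
\]
Suppose that $Y_{K-1}<1/2$ for some child of the root. Along a path of outer children
below it, $Y_k\le8$. By \eqref{topdegrees}, another child of the root has
$Y_{K-1}\ge c(k_0)2^{\tau K}$. Along a path below that child, $Y_k\ge1/2$ always, and
$Y_k\ge2^{\tau K/2}$ for at least $\tau K/4$ values of $k$. On any path, \eqref{ohm}
gives
\[
 \sigma_\rt=\Sigma_{k_0}(2^{k_0}Y_{k_0})+\frac13\sum_{k=k_0}^{K-1}(k\log2-\log Y_k)+O_{k_0}(K).
\]
Comparing the two paths, we get $c\tau^2K^2\le C(k_0)K$, which is false for large $K$.
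Thus $Y_k\ge1/2$ for $k_0\le k\le K-1$.

\emph{Step 3. Upper bound for $k\ge k_0$.}
For $I\ge2^{k-1}$ we have $e_k(I)\ge1/17$. By \eqref{sibling}, $I_c\le3^{17/18}I_o$, so
no child receives more than the fraction $0.49$. Therefore $Y_k\le0.98(Y_{k+1}+8)$ and
\[
 Y_k\le400+0.98^{K-1-k}C(k_0)2^{\tau K}.
\]
For large $K$ this is at most $401$ when $k<K/2$, and at most $2^{3\tau k}$ when
$k\ge K/2$. The lemma follows for $k\ge k_0$.

\emph{Step 4. The heights $k<k_0$.}
Here $I_c/I_o=3^{1/(k+3/4)}$ and the parent has $\delta_v=0$. Passing from the parent
to a child of height $k$ thus multiplies $I_v/d_v^2$ by $e^{O(1/k)}$. The product of
these factors lies between $k_0^{-C}$ and $k_0^C$.
\end{proof}

By \eqref{leaf}, nodes of height one have $\sigma_v=\sigma_0+O(\log k_0)$. Let $100L$
be the minimum of $e^{\sigma_v}$ over these nodes. For a vortex $j$, put
$\ell_j=e^{\sigma_v}/100$ if its parent $v$ has height one, and $\ell_j=L$ otherwise.
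Then
\[
 L\le\ell_j\le k_0^CL\le L^{1+\tau},\qquad\Lambda_1=L^{4/3}k_0^{O(1)},\qquad
 I_v\ge L^{-4-}\quad(v\ne\rt).
\]

\subsection{The box of configurations}
Choose $t_v^*\in\C$ with $|t_v^*|=e^{\sigma_v}$, $t^*_\rt>0$ and
$\kappa_w(t_w^*/t^*_{\hat w})^3>0$. We take the cube roots by a fixed rule, so that
$t_v^*$ is independent of the pattern at heights $k\ge2$. Set
\[
 \varsigma_k=\Lambda_k^{-9/8},\qquad\eta_k=\Lambda_k^{-1/20},\qquad
 \Delta_k=\sum_{l\ge k}\eta_l,\qquad\bar\alpha_k=k_0^{-1/4}+\Delta_2+\dots+\Delta_k .
\]
Note that $\sum_k\Delta_k\le Ck_0^2\eta_1$, which is exponentially small in $k_0$.
The unknowns attached to a node $v$ of height $k$ are a dilation $\alpha_v$, an angle
$\theta_v$ (except at the root), and a shape $b_v$ with $b_{v,1}=0$ and $b_{v,2}=1$.
They range over the box
\begin{equation}\label{box}
 |\alpha_v|\le\bar\alpha_k,\qquad|\theta_v|\le\eta_k,\qquad
 |\re(b_{v,i}-b_i^0)|,\ |\im(b_{v,i}-b^0_i)|\le\varsigma_k\quad(i\ge3).
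\end{equation}
Let $\vartheta_v$ be the sum of the angles on the path from $v$ to the root, with
$\vartheta_\rt=0$. We define sizes and positions by
\[
 t_v=t_v^*e^{\alpha_v+i\vartheta_v},\qquad z_\rt=0,\qquad
 z_w=z_v+t_vb_{v,i}\quad\text{for the $i$th child $w$ of $v$}.
\]
The vortex $j$ is placed at $a_j=z_j$. Each $z_w$ is the position of a vortex, reached
from $w$ through first children. If $w$ is a node and its parent $v$ has height $k$,
then Lemma~\ref{network} gives
\begin{equation}\label{ratio}
 \Lambda_k^{-1-}\le\lambda_w:=|t_w/t_v|\le\Lambda_k^{-1+}.
\end{equation}
For every child $w$ of $v$, put $R_w=|t_v|/20$. At the root we multiply this radius
by $\min|b_i^0-b_l^0|$. Let $D_w=B_{R_w}(z_w)$ and $D_\rt=\R^2$. We write $j\preceq w$
if the vortex $j$ equals $w$ or lies below $w$. These vortices are within distance
$R_w/4$ of $z_w$, and within $2|t_w|$ if $w$ is a node. All others are at distance
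more than $10R_w$.

A node of height $k$ has at most $d_v^2\le C5^k$ vortices below it. By \eqref{ratio},
its children are separated by at least $c\ell_j\Lambda_1^{(k-1)/2}$ for each
$j\preceq v$. Taking $\Lambda_1^{\tau/2}\ge5$, we obtain the counting condition in
\eqref{admissible} with an absolute constant $C_0$. We also obtain, for $R=R_w$,
\begin{equation}\label{scales}
\begin{gathered}
 R\ge L,\qquad|q_v|\le R^+,\qquad\Lambda_k\le L^{4/3}R^+,\\
 R\ge\max(L^{7/3-},\Lambda_k)\quad\text{if }k\ge2,\qquad
 |t_w|\le R/L\quad\text{if $w$ is a node}.
\end{gathered}
\end{equation}
Split the field as $F=F_w+F^w$, where $F_w=\sum_{j\preceq w}d_j/(z-a_j)$.

\begin{lemma}\label{multipole}
Let $w$ be the $i$th child of a node $v$ of height $k$, and let $y=z-z_w$.
If $w$ is a node, then
\begin{equation}\label{inner}
 F_w=\frac{d_w}{2t_w}G\Big(\frac y{t_w}\Big)+E_w,\qquad
 |E_w|\le C|d_w|\varsigma_k|t_w||y|^{-2}\qquad(|y|\ge3|t_w|).
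\end{equation}
In all cases, for $|y|\le4R_w$,
\begin{equation}\label{external}
 F^w=\frac{q_v}{t_v}\Big(\sum_{l\ne i}\frac{\gamma_l}{b_{v,i}+y/t_v-b_{v,l}}
 +O(\Lambda_k^{-3/2})\Big),\qquad
 |F^w|\le C\frac{|q_v|}{R_w}\Big(\varsigma_k+\frac{|y|}{R_w}\Big).
\end{equation}
Every configuration in the box \eqref{box} is admissible.
\end{lemma}
\begin{proof}
We prove \eqref{inner} by induction on the height. If it holds for a child $w'$ of
$w$, then at distance comparable to $|t_w|$ the field $F_{w'}$ differs from
$d_{w'}/(z-z_{w'})$ by at most
$C|d_{w'}|(\varsigma_k\lambda_{w'}+\lambda_{w'}^3)/|t_w|$. For large $k_0$ this is at
most $|d_w|\Lambda_k^{-2}/|t_w|$, so the constants do not accumulate. On
$|y|=3|t_w|$, the sum of the simple poles differs from the first term in
\eqref{inner} by $O(|d_w|\varsigma_k/|t_w|)$. Since $E_w$ is holomorphic outside this
circle and $O(y^{-2})$ at infinity, the maximum principle gives \eqref{inner}.

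We prove \eqref{external} downwards from the root. The second estimate follows from
the first, because $A_i(b^0)=0$. By what we have just shown, the siblings of $w$
produce the sum in \eqref{external}, with a relative error $O(\Lambda_k^{-2})$. The
remaining term is $F^v$, which vanishes at the root. Otherwise, the second estimate
for $v$ bounds it by $\Lambda_k^{-2+}|q_v/t_v|$ on $|z-z_v|\le3|t_v|$. This closes the
induction.

Finally, for a vortex $w=j$ we have $|H_j(a_j)|\le C|q_v|\varsigma_k/R_w$. This is at
most $L^{-5/2+}$ if $k=1$, and at most $L^{-7/3+}$ if $k\ge2$. Both are less than
$\epsilon_j$.
\end{proof}

\section{The reduced equations and the proof of the main theorem}\label{proof}

For each point of the box, let $u$ and $c$ be given by Proposition~\ref{nonlinear}.
We must find a point at which $c=0$. We first express $c$ through residues of the
Hopf differential on the annuli that separate the clusters. These residues are then
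compared with the model network, and the sign conditions needed for a fixed point
argument follow from a maximum principle on the tree.

For a vortex $j$ define
\[
 \cF_j=-\frac1\pi\int_{B_2(a_j)}\mu_c\,\partial_z|u|^2\,dx,\qquad
 \cM_j=-\frac1\pi\int_{B_2(a_j)}(z-a_j)\mu_c\,\partial_z|u|^2\,dx .
\]
Since $|u|^2=f^2+O(\epsilon_j)$ in $C^1(B_2(a_j))$, we have
$\cF_j=-\bar c_j\frac1{2\pi}\int\chi sff'\,dx+O(\epsilon_j|c_j|)$ and
$\cM_j=O(\epsilon_j|c_j|)$. Thus
\begin{equation}\label{multipliers}
 |c_j|\le C|\cF_j|\le C\epsilon_j,\qquad|\cM_j|\le C\epsilon_j|\cF_j| .
\end{equation}
For a vertex $w$, define the \emph{force} and the \emph{flux} by
\[
 \cF_w=\sum_{j\preceq w}\cF_j,\qquad
 \Phi_w=\frac1{2\pi}\int_{D_w}W^2\,dx-d_w^2+\sum_{j\preceq w}\big((a_j-z_w)\cF_j+\cM_j\big).
\]
For a node $v$, these definitions give
\begin{equation}\label{balance}
 \cD_v:=\sum_{\hat w=v}(z_w-z_v)\cF_w
 =\Phi_v+\delta_v-\sum_{\hat w=v}\Phi_w
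 -\frac1{2\pi}\int_{D_v\setminus\bigcup D_w}W^2\,dx .
\end{equation}

\begin{proposition}\label{residues}
We have $\cF_\rt=\Phi_\rt=0$. If $w$ is a child of a node $v$ of height $k$, then
\begin{equation}\label{force}
 \frac{t_v\cF_w}{2d_wq_v}=A_w(b_v)+O(\Lambda_k^{-5/4}).
\end{equation}
If $k\ge2$ and $w$ is a node, then
\begin{equation}\label{flux}
 \Phi_w=I_w\big(e^{3(\alpha_w-\alpha_v+i\theta_w)}+O(\Lambda_k^{-1/12})\big).
\end{equation}
If $k\ge2$, the fluxes of the children that are vortices and the integral in
\eqref{balance} are $O((I_v+\delta_v)\Lambda_k^{-1/12})$.
\end{proposition}
\begin{proof}
Put $R=R_w$, $y=z-z_w$ and $\mathcal A=\{R<|y|<2R\}$. For a function $\phi$ on
$\mathcal A$, let $\Res\phi$ be the mean over $\rho\in(R,2R)$ of
$\frac1{2\pi i}\oint_{|y|=\rho}\phi\,dz$. Then
$|\Res\phi|\le R^{-1}\|\phi\|_{L^1(\mathcal A)}$. Set
\[
 \cE=R^{-2+}+L^{-2}R^{-1+}+L^{-4}R^{-1/2+}.
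\]

\emph{Step 1. The Hopf differential.}
By \eqref{proj}, the function $\mathcal H=-4\,\partial_zu\,\partial_z\bar u$ satisfies
\[
 \partial_{\bar z}\mathcal H=-\tfrac12\partial_z(W^2)-\mu_c\,\partial_z|u|^2 .
\]
Away from the vortices, $\mathcal H=|u|^2(F+\vv)^2-4(\partial_z|u|)^2$ with
$\vv=2i\Psi_z$. There the bound on $\|\xi\|$ gives
\[
 |W|+\big|\nabla|u|\big|\le r^{-2+}+L^{-2}r^{-5/4+},\qquad
 |F+\vv|\le r^{-1+}+L^{-2}r^{-3/4+}.
\]
Hence $R^2(|\mathcal H-(F+\vv)^2|+W^2)\le\cE$ on $\mathcal A$. There are at most $R^+$
vortices below $v$, so the integral in \eqref{balance} is also at most $\cE$.
Applying Stokes' formula to $\mathcal H$ and $y\mathcal H$, we obtain
\begin{equation}\label{stokes}
 R\,|\cF_w-\Res(F+\vv)^2|+|d_w^2+\Phi_w-\Res y(F+\vv)^2|\le\cE .
\end{equation}

\emph{Step 2. The force.}
Write $\vv=\vv_{\rm in}+\vv_{\rm mid}+\vv_{\rm out}$, by restricting the field $X$ of
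Lemma~\ref{phase} to $|y|<R/2$, to $R/2\le|y|\le4R$, and to $|y|>4R$. By
\eqref{kernel} and \eqref{Xbound},
\begin{equation}\label{pieces}
 |\vv_{\rm in}|+|\vv_{\rm out}|\le L^{-1}R^{-2+}\ \text{ on }\mathcal A,\qquad
 \|\vv_{\rm mid}\|_{L^2}\le R^{-2+}+L^{-2}R^{-1+}.
\end{equation}
Since $\|F\|_{L^2(\mathcal A)}\le R^+$, we may omit $\vv$ in \eqref{stokes} at the cost
of an error $L^{-1}R^{-1+}$. The same argument applies to annuli about the origin
with $R\to\infty$, and yields $\cF_\rt=\Phi_\rt=0$. By \eqref{scales},
\[
 \cE+L^{-1}R^{-1+}\le L^{-7/4}R^{-1/5}\le\Lambda_k^{-5/4}.
\]
Lemma~\ref{multipole} gives
\[
 \Res F^2=2\Res F_wF^w=2d_w\frac{q_v}{t_v}\big(A_w(b_v)+O(\Lambda_k^{-3/2})\big).
\]
This proves \eqref{force}.

\emph{Step 3. The phase correction does not affect the flux.}
Let $k\ge2$. We claim that
\begin{equation}\label{novv}
 |\Res y(F+\vv)^2-\Res yF^2|\le\cE .
\end{equation}
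The terms containing $\vv_{\rm mid}$ and the terms quadratic in $\vv$ are covered by
\eqref{pieces}. The product $yF_w\vv_{\rm in}$ is holomorphic for $|y|>R/2$ and is
$O(y^{-2})$ at infinity, while $yF^w\vv_{\rm out}$ is holomorphic for $|y|<4R$. Neither
has a residue. Since $\Res\vv_{\rm out}=0$, \eqref{inner} and \eqref{scales} give
\[
 |\Res yF_w\vv_{\rm out}|=|\Res(yF_w-d_w)\vv_{\rm out}|\le L^{-2}R^{-1+}.
\]
By \eqref{kernel}, Cauchy's formula and \eqref{external},
\[
 |\Res yF^w\vv_{\rm in}|\le\int_{|y|<R/2}|X|\,|(yF^w)'|
 \le R^{-1+}\int_{|y|<R/2}|X|\Big(\varsigma_k+\frac{|y|}R\Big).
\]
Here $\varsigma_k\le1/L$ and $\int|X|\le L^{-1}R^+$. The vortices $j\preceq w$ satisfy
$|a_j-z_w|\le2R/L$. Writing $|y|\le2R/L+r$ and using the second bound in
\eqref{Xbound}, we get $\int|X||y|\le L^{-2}R^{1+}$. So this residue is also at most
$L^{-2}R^{-1+}$, and \eqref{novv} follows.

\emph{Step 4. The flux.}
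For $k\ge2$, \eqref{scales} gives $\cE\le L^{-4}R^{-1/10}$. Since all currents are at
least $L^{-4-}$, it follows that $\cE\le I_{w'}\Lambda_k^{-1/12}$ for every node $w'$
other than the root. If $w$ is a vortex, then $\Res yF^2=d_w^2$, and the last
assertion of the proposition follows. If $w$ is a node, \eqref{inner} gives on
$\mathcal A$
\[
 F_w=\frac{d_w}y+\frac{M_w}{y^2}+\frac{3d_wt_w^3}{2y^4}
 +O\Big(\frac{|d_w|(\varsigma_k\lambda_w^2+\lambda_w^6)}R\Big),\qquad
 |M_w|\le C|d_w|\varsigma_k|t_w| .
\]
Together with \eqref{external}, this yields
\begin{align*}
 \Res yF^2-d_w^2&=2M_wF^w(z_w)+\tfrac32d_wt_w^3(F^w)''(z_w)+O(d_w^2\varsigma_k\lambda_w^2)\\
 &=\kappa_wd_w^2(t_w/t_v)^3+O\big(d_w^2(\varsigma_k^2\lambda_w+\varsigma_k\lambda_w^2)\big).
\end{align*}
By \eqref{ohm}, the main term is $I_we^{3(\alpha_w-\alpha_v+i\theta_w)}$. By
\eqref{ratio}, the relative error is at most $\Lambda_k^{-1/8+}$. This proves
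\eqref{flux}.
\end{proof}

We use the theorem of Poincar\'e and Miranda \cite{Miranda}: a continuous map from a
box in $\R^n$ to $\R^n$ has a zero if, for each $i$, its $i$th component is positive
on one of the two faces perpendicular to the $i$th axis and negative on the other.

\begin{proposition}\label{reduced}
If $k_0$ is large and $d$ is large in terms of $k_0$, then for every pattern there is
a point of the box \eqref{box} at which $c=0$.
\end{proposition}
\begin{proof}
To the unknowns $b_v$, $\theta_v$ and $\alpha_v$ we associate, respectively, the
equations
\begin{equation}\label{system}
 J^{-1}\Big(\frac{t_v\cF_w}{2d_wq_v}\Big)_{w}=0,\qquad\im\Phi_v=0,\qquad\re\cD_v=0,
\end{equation}
where $w$ runs over the children of $v$ other than the first two. The left sides are
continuous on the box. Let $k$ be the height of $v$.

\emph{Step 1. Shapes and angles.}
By \eqref{force}, the first expression is $b_v-b^0+O(\varsigma_k^2+\Lambda_k^{-5/4})$,
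and the error is $o(\varsigma_k)$. By \eqref{flux},
\[
 \im\Phi_v=I_v\big(e^{3(\alpha_v-\alpha_{\hat v})}\sin3\theta_v+o(\eta_k)\big).
\]
These expressions have the required signs on the corresponding faces.

\emph{Step 2. Dilations for $k\ge2$.}
By \eqref{balance} and Proposition~\ref{residues},
\[
 \re\cD_v=I_ve^{3(\alpha_v-\alpha_{\hat v})}+\delta_v-\sum_wI_we^{3(\alpha_w-\alpha_v)}
 +o(\eta_k)(I_v+\delta_v),
\]
where the first term is absent at the root. On the face $\alpha_v=\bar\alpha_k$ we
have $\alpha_v-\alpha_{\hat v}\ge-\Delta_{k+1}$ and $\alpha_w-\alpha_v\le-\Delta_k$.
Using \eqref{kirchhoff} and $\Delta_k-\Delta_{k+1}=\eta_k$, we find
\[
 \re\cD_v\ge(I_v+\delta_v)\big(e^{-3\Delta_{k+1}}-e^{-3\Delta_k}-o(\eta_k)\big)>0 .
\]
On the opposite face, in the same way,
$\re\cD_v\le(I_v+\delta_v)(e^{3\Delta_{k+1}}-e^{3\Delta_k}+o(\eta_k))<0$.

\emph{Step 3. Dilations for $k=1$.}
Here $\varsigma_1=\varsigma_2=L^{-3/2}k_0^{O(1)}$ and $R_v=L^{7/3}k_0^{O(1)}$. By
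\eqref{external}, Proposition~\ref{surplus} applies on $D_v$. Since
$\log|t_v|=\sigma_0+O(\log k_0)$, equation \eqref{leaf} gives
\[
 \frac1{2\pi}\int_{D_v}W^2\,dx-4=I_v\big(e^{-4\alpha_v}+O(k_0^{-1/2})\big).
\]
By \eqref{multipliers}, $\sum_{j\preceq v}\cM_j=O(|t_v|^{-4})=O(I_v/k_0)$. The
definition of $\Phi_v$ and \eqref{flux} now yield
\[
 \re\cD_v=I_v\big(e^{3(\alpha_v-\alpha_{\hat v})}-e^{-4\alpha_v}+O(k_0^{-1/2})\big).
\]
On the faces $\alpha_v=\pm k_0^{-1/4}$ we have
$\pm(\alpha_v-\alpha_{\hat v})\ge-\Delta_2$. So this expression has the sign of
$\alpha_v$. The theorem of Poincar\'e and Miranda therefore gives a solution of
\eqref{system}.

\emph{Step 4. The multipliers vanish.}
We show, downwards from $\cF_\rt=0$, that all forces vanish at this point. Suppose
that $\cF_v=0$, and let $w_1,w_2$ be the first two children of $v$. By
\eqref{system}, the other children have zero force. Hence $\cF_{w_1}=-\cF_{w_2}$ and
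$\cD_v=t_v\cF_{w_2}$. We know that $\re\cD_v=0$ and that $\im\Phi=0$ at every node,
including the root. At a vortex $j$ we have $\im\Phi_j=\im\cM_j$. The imaginary part
of \eqref{balance} and \eqref{multipliers} thus give
$|t_v||\cF_{w_2}|\le CL^{-2}|\cF_{w_2}|$. So both remaining forces vanish. By
induction $\cF_j=0$ for all vortices, and $c=0$ by \eqref{multipliers}.
\end{proof}

It remains to show that different patterns give different solutions.

\begin{proof}[Proof of Theorem~\ref{main}]
By complex conjugation we may assume that $d>0$. Propositions~\ref{nonlinear}
and~\ref{reduced} provide a solution of \eqref{equation} of degree $d$ for each
pattern. Below, $o(1)$ denotes a quantity that is small when $k_0$ and $d$ are large,
uniformly over the tree. In particular $\vartheta_v=o(1)$ for all $v$.

Let $v_0$ be the node of height two reached from the root through first children. The
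three possible positions of its vortex child, seen from $z_{v_0}$, have directions
$e^{i\vartheta}+o(1)$, where the three angles $\vartheta$ differ by $2\pi/3$ and do not
depend on the pattern. We fix one of these positions with $|\sin\vartheta|\ge1/2$, and
keep only the $3^{M-1}$ patterns that make this choice.

Suppose that $u$ and $u'$ come from two such patterns and that $u'=T\circ u\circ g$.
Then $g$ maps the zero set of $u'$ onto that of $u$. The tree can be read from the
zero set. Indeed, the zeros belonging to a node $v$ split into one group for each
child, and the diameters of these groups are $o(1)$ times their mutual distances,
which are comparable to $|t_v|$. A group has diameter at most $2$ if it belongs to a
vortex, and at least $L$ if it belongs to a node. Thus $g$ induces an isomorphism of
the two trees, which multiplies all degrees by a common sign. The children of the
root have distinct values of $|d_w|$, so their labels are preserved. The first two
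lie on the real axis, at $0$ and at $t_\rt>0$. Hence the linear part of $g$ is within
$o(1)$ of the identity or of complex conjugation.

The second case is impossible. The central child of a node below the root is the
only child whose degree has the opposite sign to that of the node, so $g$ preserves
$v_0$. It must then preserve the direction $e^{i\vartheta}+o(1)$ of the vortex child
of $v_0$, contrary to $|\sin\vartheta|\ge1/2$.

In the first case, recall that $\arg t_v=\arg t_v^*+o(1)$ and that $t_v^*$ is
independent of the pattern at heights $k\ge2$. By induction from the root, $g$
preserves the labels of the children of all these nodes. The two patterns therefore
coincide, and our $3^{M-1}$ solutions are pairwise inequivalent.

Now let $(g,T)$ be a symmetry of one of these solutions. The argument above applies
to every power of $g$. So the linear part of $g$ is a rotation all of whose powers
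are close to the identity, and $g$ is a translation. The zero set is compact and
nonempty, so $g$ is the identity. Since $d\ne0$, the range of $u$ is not contained in
a line, and $T$ is the identity as well.

Finally, $d\le(1+2h)p2^{K-1}$ gives $M\ge d^2/(16(1+2h)^2)$. Since
$\log3>(1+2h)^2$ for large $k_0$, we have $3^{M-1}\ge e^{d^2/16}$ for all large $d$.
\end{proof}

\appendix
\section{Nondegenerate equilibria}\label{algebra}

Equilibria of point vortices with generic charges were counted by O'Neil
\cite{ONeil}. We also need the coefficients $\kappa_i$ to be nonzero, so we give a
direct argument.

\begin{proof}[Proof of Lemma~\ref{generic}]
For $n\ge4$, the quadric $\mathcal Q_n=\{\gamma\in\C^n:\sum_{i<l}\gamma_i\gamma_l=0\}$
is irreducible and smooth away from zero. Call $\gamma\in\mathcal Q_n$ \emph{good} if
$\gamma_1\gamma_2\ne0$ and $\gamma$ has a nondegenerate equilibrium $b$ at which all
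the numbers $N_i=\sum_{l\ne i}\gamma_l(b_i-b_l)^{-3}$ are nonzero. The good set is
open by the implicit function theorem, and constructible by Chevalley's theorem.

We show by induction that there is a good $\gamma$ whose field
$G_\gamma=\sum_i\gamma_i/(z-b_i)$ has a zero $z_0\notin\{b_i\}$ with
$G_\gamma'(z_0)G_\gamma''(z_0)\ne0$. For $n=4$ we take the triangle. Its field is
$P'/P$ with $P=z^2-1/z$. At a zero $z_0$ of $P'$ we have $P''=6$ and
$P'''=6z_0^{-4}$, as required.

Given such a $\gamma$ for $n$, the vector $(\gamma,0)$ is good for $n+1$, with
$b_{n+1}=z_0$. Indeed, the matrix $J$ is block triangular with new diagonal entry
$\beta=G_\gamma'(z_0)$, and $N_{n+1}=G_\gamma''(z_0)/2$. Take a nearby good vector
whose last entry $\varepsilon$ is nonzero. In the variable $y=z-b_{n+1}$, its field is
$\varepsilon/y+(\beta+o(1))y+O(y^2)$. This has a zero with
$y^2=-(1+o(1))\varepsilon/\beta$. At this zero the first derivative is $2\beta+o(1)$,
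and the second is $2\varepsilon/y^3+O(1)$, which is large. The induction is complete.

A constructible subset of $\mathcal Q_n$ with nonempty interior contains a nonempty
Zariski open set. We may shrink this set so that the $\gamma_i$ are nonzero and the
$\gamma_i^2$ are distinct. Near a nonzero real point, the real locus of
$\mathcal Q_n$ is totally real of maximal dimension, so it is not contained in a
proper algebraic subset. Now take $n=p^2$. The vector with $p(p+1)/2$ entries equal
to $1$ and $p(p-1)/2$ entries equal to $-1$ lies in $\mathcal Q_n$ and has sum $p$. We
approximate it by a real point of the Zariski open set and rescale so that the sum
is again $p$. Then $\sum\gamma_i^2=p^2$ and $\kappa_i=3N_i/\gamma_i\ne0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AMPW} W. Ao, M. Musso, F. Pacard and J. Wei, Solutions without any symmetry
for semilinear elliptic problems, \emph{J. Funct. Anal.} 270 (2016), 884--956.
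\bibitem{BBH} F. Bethuel, H. Brezis and F. H\'elein, \emph{Ginzburg--Landau Vortices},
Birkh\"auser, 1994.
\bibitem{Brezis} H. Brezis, Some of my favorite open problems, \emph{Rend. Lincei Mat.
Appl.} 34 (2023), 307--335.
\bibitem{BMR} H. Brezis, F. Merle and T. Rivi\`ere, Quantization effects for
$-\Delta u=u(1-|u|^2)$ in $\R^2$, \emph{Arch. Rational Mech. Anal.} 126 (1994), 35--58.
\bibitem{CLWY} H.-G. Chen, Y. Liu, J. Wei and W. Yang, On Brezis' open problem 2.4,
arXiv:2610.34979.
\bibitem{CWYY} H.-G. Chen, J. Wei, H. Yan and W. Yang, Finite potential energy for
entire solutions of the planar Ginzburg--Landau equation, arXiv:2607.17490.
\bibitem{CGLYY} S. Chen, C. Gui, Y. Liu, J. Yang and W. Yang, Symmetry breaking for the
complex sine-Gordon equation, arXiv:2606.14104.
\bibitem{DKM} M. del Pino, M. Kowalczyk and M. Musso, Variational reduction for
Ginzburg--Landau vortices, \emph{J. Funct. Anal.} 239 (2006), 497--541.
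\bibitem{DLMWY} M. del Pino, Y. Liu, M. Musso, J. Wei and W. Yang, Nondegeneracy and
Morse index of Ginzburg--Landau vortices, arXiv:2608.04976.
\bibitem{Esposito} P. Esposito, Some remarks concerning symmetry-breaking for the
Ginzburg--Landau equation, \emph{J. Funct. Anal.} 265 (2013), 2189--2203.
\bibitem{HH} R.-M. Herv\'e and M. Herv\'e, \'Etude qualitative des solutions r\'eelles
d'une \'equation diff\'erentielle li\'ee \`a l'\'equation de Ginzburg--Landau,
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 11 (1994), 427--440.
\bibitem{Kurzke} M. Kurzke, The correlation coefficient for vortices in the plane,
arXiv:1810.08457.
\bibitem{LWX} Y. Y. Li, J. Wei and H. Xu, Multi-bump solutions of
$-\Delta u=K(x)u^{(n+2)/(n-2)}$ on lattices in $\R^n$, arXiv:1305.4698.
\bibitem{LYYYZ} X. Lin, D. Yang, S. Yang, W. Yuan and Y. Zhang, A solution of Problem
2.5 by Brezis on the planar Ginzburg--Landau equation, arXiv:2609.19020.
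\bibitem{LZ} Y. Liu and L. Zhao, Stable solutions of the Ginzburg--Landau equation,
arXiv:2612.09577.
\bibitem{Miranda} C. Miranda, Un'osservazione su un teorema di Brouwer, \emph{Boll. Un.
Mat. Ital.} (2) 3 (1940), 5--7.
\bibitem{Mironescu} P. Mironescu, Les minimiseurs locaux pour l'\'equation de
Ginzburg--Landau sont \`a sym\'etrie radiale, \emph{C. R. Acad. Sci. Paris S\'er. I}
323 (1996), 593--598.
\bibitem{ONeil} K. A. O'Neil, Stationary configurations of point vortices,
\emph{Trans. Amer. Math. Soc.} 302 (1987), 383--425.
\bibitem{OS} Yu. N. Ovchinnikov and I. M. Sigal, Symmetry-breaking solutions of the
Ginzburg--Landau equation, \emph{J. Exp. Theor. Phys.} 99 (2004), 1090--1107.
\bibitem{PR} F. Pacard and T. Rivi\`ere, \emph{Linear and Nonlinear Aspects of
Vortices: The Ginzburg--Landau Model}, Birkh\"auser, 2000.
\end{thebibliography}
\end{document}
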